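\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\am}{\mathfrak a}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathcal B}
\newcommand{\ff}{\mathsf f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ai}{\operatorname{Ai}}

\begin{document}

\centerline{\Large\bf Order one instability of every attached shear layer}
\smallskip
\centerline{\Large\bf in three dimensions}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsection*{Abstract}

We study Prandtl layers of shear type for the three dimensional Navier Stokes equations with no-slip condition. We prove that every attached layer, including those which are stable for Euler equations, is unstable at order one. Perturbations of the data and of the force which are smaller than any power of the viscosity change the velocity by a fixed amount, in a time which tends to zero. The mean profile itself changes, and its new shape can be prescribed. For increasing profiles, the layer of size $\sqrt\nu$ can be made to disappear. The proof follows a Tollmien Schlichting wave and the streaks which it amplifies.

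\section{Introduction}

We consider the Navier Stokes equations for $(x,z)\in(\mathbb R/2\pi\mathbb Z)^2$ and $y>0$,
\begin{equation}\label{NS}
\partial_tu^\nu+(u^\nu\cdot\nabla)u^\nu+\nabla p^\nu-\nu\Delta u^\nu=f^\nu,\qquad
\nabla\cdot u^\nu=0,\qquad u^\nu|_{y=0}=0 .
\end{equation}
Let $U_s(t,\eta)$ be a smooth solution on $[0,1]\times[0,\infty)$ of
$$
\partial_tU_s=\partial_\eta^2U_s,\qquad U_s(t,0)=0 .
$$
Then
$$
u^P=\bigl(U_s(t,y/\sqrt\nu),0,0\bigr)
$$
solves \eqref{NS} with $f^\nu=0$. It is a Prandtl layer under a uniform flow. We set $U_0=U_s(0,\cdot)$. We call the layer \emph{attached} if
$$
U_0'(0)>0,\qquad U_0(\eta)>0\quad\hbox{for }\eta>0,
$$
and if, for some $U_+>0$ and $\eta_0>0$, all derivatives of $U_s-U_+$ are bounded by multiples of $e^{-\eta_0\eta}$. The basic example is $U_+\operatorname{erf}(\eta/(2\sqrt{1+t}))$, the layer over an impulsively started plate.

Prandtl's description is valid for analytic data \cite{SC}, for vorticity supported away from the wall \cite{Ma}, and for plane Gevrey perturbations of concave layers \cite{GMM}. For perturbations which are $O(\nu^N)$ in Sobolev spaces, the known results depend on the profile.

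\begin{itemize}
\item If $U_0$ is unstable for Euler equations, the layer is nonlinearly unstable \cite{Gr}. For analytic profiles the perturbation reaches order one in $L^\infty$ \cite{GN1}. Three dimensional layers with a cross flow have their own unstable modes \cite{LMWZ}.
\item If $U_0$ is stable for Euler equations, as concave profiles are, only the slowly growing Tollmien Schlichting waves are available \cite{GGN}. They have been followed up to an amplitude which is a positive power of $\nu$, in \cite{GN2} and then by Bian and Grenier \cite{BG}.
\end{itemize}

In the second case the perturbations obtained so far vanish with $\nu$. These results therefore do not contradict $u^\nu=u^P+o(1)$. Bian and Grenier suggest that the wave may saturate and then undergo a three dimensional secondary instability. We show that such an instability exists, that it acts before any saturation, and that it reaches order one.

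\begin{theorem}\label{th1}
For every attached layer there is $\sigma_0>0$ with the following property. Let $N$ be arbitrarily large and $\vartheta>0$ arbitrarily small. For $\nu$ small enough there exist a time $T^\nu\le\nu^{1/4-\vartheta}$ and a smooth solution $u^\nu$ of \eqref{NS} on $[0,T^\nu]$ such that
\begin{equation}\label{small}
\|u^\nu(0)-u^P(0)\|_{H^N}+\|f^\nu\|_{L^\infty([0,T^\nu],H^N)}\le\nu^N
\end{equation}
and
$$
\|u^\nu(T^\nu)-u^P(T^\nu)\|_{L^\infty}\ge\sigma_0 .
$$
\end{theorem}

The deviation is neither an oscillation nor a thin sublayer. It is a change of the profile, and we can choose it.

\begin{theorem}\label{th2}
Consider an attached layer. Let $I\subset(0,\infty)$ be a compact interval, let $\chi$ be smooth and supported in the interior of $I$, and set
$$
U_1=U_0+(\chi^2)' .
$$
Assume that $U_i'>0$ and $0<U_i<U_+$ on $I$, for $i=0,1$. Then, for every $N$ and $\vartheta>0$, there is $c_1>0$ such that, for $\nu$ small enough, there exist $T^\nu\le\nu^{1/4-\vartheta}$ and a smooth solution of \eqref{NS} satisfying \eqref{small} and
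$$
\bigl\|u^\nu(T^\nu)-\bigl(U_1(y/\sqrt\nu),0,0\bigr)\bigr\|_{L^\infty}\le\nu^{c_1}.
$$
\end{theorem}

Here $\chi^2$ is the amount of momentum which has crossed the level $\eta$ towards the wall. The profile is thus mixed in a time during which Prandtl's equation predicts no change. In particular, Prandtl's solution is not even the weak limit of the rescaled velocity at the times $T^\nu$. The mixing may be complete.

\begin{theorem}\label{th3}
Consider an attached layer with $U_0'>0$ everywhere. There exist times $T^\nu\to0$ and smooth solutions of \eqref{NS} which, for each $N$, satisfy \eqref{small} when $\nu$ is small, and such that, for every $\eta_1>0$,
$$
\sup_{y\ge\eta_1\sqrt\nu}\bigl|u^\nu(T^\nu)-(U_+,0,0)\bigr|\longrightarrow0 .
$$
In particular $\|\nabla u^\nu(T^\nu)\|_{L^2}/\|\nabla u^P(T^\nu)\|_{L^2}\to\infty$.
\end{theorem}

The scale $\sqrt\nu$ is then absent from the limit. The velocity drop occurs in a thinner wall layer, and the momentum deficit is spread over a thicker outer layer, as in a turbulent boundary layer.

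As in \cite{GN1,BG}, our solutions have a force of size $\nu^N$. We do not remove it. We do not treat plane perturbations or layers which depend on $x$, and our solutions still converge to the Euler flow in $L^2$.

\medskip

The proof has three steps.

First we take an \emph{oblique} Tollmien Schlichting wave very close to the lower neutral curve. In the time unit of the wave, its growth rate $\delta$ is small, and it can be followed up to the amplitude $\delta^{7/8}$.

Such a wave makes the streamlines of the whole layer slightly helical. This amplifies thin streaks, at a rate proportional to the amplitude $\delta^{7/8}$, hence much faster than the wave grows. We give the streaks a small tilt. The shear then refines them until viscosity kills them. Each packet of streaks is a pulse which starts and ends at a negligible size, and moves a little momentum. A long train of pulses changes the profile by order one.

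Finally we show that this change does not disturb the wave.

The amplification of streamwise vortices by a wave is the mechanism of Craik and Leibovich \cite{CL}, studied formally in strong shear by Craik \cite{Cr}; see also \cite{HS}. The description of the streaks comes from geometric optics \cite{LH,Ch}. Short waves amplified from very small seeds also drive recent constructions of singularities for forced equations \cite{CMZ,OA}. The use of pulses which are first amplified, then sheared and damped, to supply a given stress is an idea we take from \cite{OA}. We use no result of these papers.

Section \ref{sec2} contains the linear theory. Section \ref{sec3} constructs the wave, and Section \ref{sec4} the pulses. In Section \ref{sec5} we glue them and prove the Theorems.

\subsubsection*{Notations}

All functions depend on a small parameter $\kappa\sim\nu^{1/8}$, and $\eps$ is a small positive power of $\kappa$. We write $f=O(\rho)$ if each derivative of $f$, in the variables in use, is bounded by $C\rho|\log\kappa|^C$, where $C$ depends on the derivative. We write $\kappa^{j-}$ for $\kappa^j\eps^{-C_0}$, where $C_0$ is an absolute constant. The mean in the phase $\theta$ is $\la f\ra$, and $f_n$ is the coefficient of $e^{in\theta}$. For $Y\ge0$ we set $\la Y\ra=1+Y$.

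\section{Preliminaries}\label{sec2}

\subsection{Scales}

We fix $I$ and $\chi$ as in Theorem \ref{th2}. We choose $\beta\in(0,\pi/2)$ such that $\mu=\tan\beta$ is an integer and
\begin{equation}\label{beta}
U_0^2,\ U_1^2<U_+^2\sin\beta\qquad\hbox{on }I .
\end{equation}
We divide lengths by $\sqrt\nu$ and velocities by $U_0'(0)\cos\beta$, and keep the same names. The viscosity becomes $\kappa^4$, with $\kappa\sim\nu^{1/8}$, and the layer is $U_s(\kappa^4t,y)$. Horizontal wave numbers now lie in $\sqrt\nu\,\mathbb Z$. This change of scale only costs fixed powers of $\nu$ in \eqref{small}.

Let $u_\parallel$ and $u_\perp$ be the components of the velocity $(u,v,w)$ along $(\cos\beta,0,\sin\beta)$ and $(-\sin\beta,0,\cos\beta)$. The parallel profile
$$
U_*=U_s\cos\beta
$$
has slope $1$ at $t=y=0$, and tends to $U_*^+=U_+\cos\beta$. The wave will depend on
$$
\tau=\kappa^2t,\qquad Y=y/\kappa,\qquad \theta=\alpha(x+\mu z)-mc\,\tau,\qquad \alpha=m\kappa\cos\beta,
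$$
where $m$ and $c$ are of order one. Its growth rate in $\tau$ and its final amplitude will be
$$
\delta=\eps^{40},\qquad a_*=\eps^{35}=\delta^{7/8},\qquad\hbox{where }\eps\sim\kappa^{\vartheta_0} .
$$
The exponent $\vartheta_0>0$ is so small that $\kappa^{1-}\le\kappa^{3/4}$. Given a large $M$, we work for
$$
0\le\tau\le T_*=M\delta^{-1}|\log\kappa|,\qquad\hbox{and set}\qquad \am(\tau)=a_*e^{\delta(\tau-T_*)} .
$$
Thus $\am(0)\le\kappa^M$.

\subsection{Approximate solutions}\label{secfix}

A \emph{class} is a vector space $\mathcal X$ of families of smooth functions, defined by countably many weighted bounds, each of which holds up to a power of $|\log\kappa|$. All functions are trigonometric polynomials in $\theta$, of degree independent of $\kappa$.

Let $\rho$ be a positive power of $\kappa$. A map $\Psi$ \emph{has gain} $\rho$ if $\Psi(0)\in\rho\mathcal X$ and if, for any $\rho'$,
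$$
X-X'\in\rho'\mathcal X\quad\Longrightarrow\quad\Psi(X)-\Psi(X')\in\rho\rho'\mathcal X .
$$
The iterates $X_{n+1}=\Psi(X_n)$, $X_0=0$, then satisfy $X_n\in\rho\mathcal X$ and $X_{n+1}-X_n\in\rho^{n+1}\mathcal X$. If $\Psi$ is Lipschitz in a parameter, in the same sense, then so are the $X_n$, with the same constant. We only iterate finitely many times, so losses of derivatives are harmless.

Our maps are made of linear operators, products and smooth functions of bounded quantities. The count which bounds $\Psi$ therefore also bounds its differences.

A quantity is \emph{negligible} if it is $O(\kappa^{M'})$, where $M'$ can be made as large as we wish by increasing $M$ and the number of iterations. An \emph{approximate solution} is one with a negligible error.

\subsection{The neutral point}

With $i^{1/3}=e^{i\pi/6}$, let
$$
g(r)=i^{-1/3}\Ai'(-i^{1/3}r)\Big/\int_{-i^{1/3}r}^{\infty}\Ai .
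$$
We use one classical fact on this function, which locates the lower branch of the neutral curve \cite{Mi,Sm,DR}; see \cite{LWZ} for a recent study of this branch. There is a real $r_0\simeq2.297$ at which $g$ is real, with $g(r_0)\simeq1.001$. We only need
\begin{equation}\label{tietjens}
g(r_0)>0,\qquad 2<r_0/g(r_0)<3 .
\end{equation}
For $n\ge1$ we define
$$
q_n(Y)=\Ai\bigl((inm)^{1/3}(Y-c)\bigr),\qquad
D_n(m,c)=\int_0^\infty q_n(Y)\bigl(Y-c+nm(U_*^+)^2\bigr)dY .
$$

\begin{lemma}\label{neutral}
There exist $m_0,c_0>0$ such that $c_0$ is a simple zero of $D_1(m_0,\cdot)$ and $D_n(m_0,c_0)\ne0$ for $n\ge2$. The zero $c(m)$ close to $c_0$ satisfies $\operatorname{Im}c'(m_0)\ne0$.
\end{lemma}

\begin{proof}
The zeros of $\Ai$ and $\Ai'$ are real. By Airy's equation, $D_n=0$ is therefore equivalent to
$$
g\bigl((nm)^{1/3}c\bigr)=(U_*^+)^2(nm)^{4/3} .
$$
As $g(r)=O(r)$ for large $r$, there is a largest integer $n_0\ge1$ with $g(n_0^{1/3}r_0)=n_0^{4/3}g(r_0)$. We set $r=n_0^{1/3}r_0$ and define $m_0,c_0$ by $(U_*^+)^2m_0^{4/3}=g(r)$ and $m_0^{1/3}c_0=r$. Then $D_n(m_0,c_0)$ vanishes only for $n=1$. By \eqref{tietjens}, $g(r)\ne r$.

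It remains to prove that $\operatorname{Im}g'(r)\ne0$. Let $q=\Ai(i^{1/3}(Y-r))$ and $h=q(0)/\int_0^\infty q$. Direct computation gives
$$
g'(r)=(r-g(r))\,h,\qquad q'(0)=ig(r)\int_0^\infty q .
$$
Since $q''=i(Y-r)q$, we have $\operatorname{Re}(q'(0)\bar q(0))=-\int_0^\infty|q'|^2<0$. This reads $g(r)\operatorname{Im}h<0$, and the claim follows.
\end{proof}

\subsection{Functional spaces}

The class $S^j$ consists of the functions $f(\tau,Y)$ such that, for all $l,l'$ and all $\eta<\eta_0$,
$$
\bigl|(\la Y\ra\partial_Y)^l(a_*^{-1}\partial_\tau)^{l'}f\bigr|\le C|\log\kappa|^C\la Y\ra^je^{-\eta y} .
$$
The class $\tilde S^j$ is defined in the same way, without the exponential. Note that $\kappa S^j\subset S^{j-1}$.

Let $\UU(Y)=U_*(0,\kappa Y)/\kappa$ and $\Delta_n=\partial_Y^2-\alpha_n^2$, where $\alpha_n=\kappa^2nm$. The Orr Sommerfeld operator is
$$
\LL_{n,c}\psi=inm\bigl[(\UU-c)\Delta_n\psi-\UU''\psi\bigr]-\Delta_n^2\psi .
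$$
We have $\UU''\in\kappa S^0$. Let $\chi_0(Y)$ be a cut-off which equals $1$ on $[0,c_0+1]$ and vanishes for $Y\ge Y_0$. For $c$ complex and close to $c_0$, we set
$$
R_c=(1-\chi_0)\,\UU''/(\UU-c)\in\kappa S^{-1} .
$$

\begin{lemma}\label{rayleigh}
The equation $\Delta_n\Phi_n=R_c\Phi_n$ has an exponentially decaying solution $\Phi_n\in\tilde S^1$, holomorphic in $c$. For $Y\ge Y_0$ and bounded $y$, it satisfies $\Phi_n=(\UU-c)G_n$, with
\begin{equation}\label{Gn}
G_n=1+\frac{nm(U_*^+)^2}{Y-c}+O(\kappa),\qquad(\UU-c)^2G_n'=-nm(U_*^+)^2+O(\kappa).
\end{equation}
Moreover $\Phi_n=Y-c+nm(U_*^+)^2+O(\kappa\la Y\ra^2)$.
\end{lemma}

\begin{proof}
Let $A=(\UU-c)^2$ and $G_n=e^{-\alpha_nY}\tilde G$. For $Y\ge Y_0$, the equation with $\tilde G(\infty)=1$ becomes
$$
A\tilde G'=-\alpha_n\int_Y^\infty e^{-2\alpha_n(Y'-Y)}A'\tilde G\,dY' .
$$
We have $\alpha_n\int_Y^\infty|A'|\lesssim e^{-\eta y}$ and $|A|\gtrsim\min(Y,\kappa^{-1})^2$. This Volterra equation thus has a solution, with $\tilde G'\in S^{-2}$. Inserting $\tilde G=1+O(1/Y)$ in the integral gives $AG_n'=-\alpha_nA(\infty)+O(\kappa)$, and then \eqref{Gn}. On $[0,Y_0]$ we continue $\Phi_n$ by the equation, in which $R_c=O(\kappa)$.
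\end{proof}

Hence $\int q_n\Phi_n=D_n+O(\kappa)$. By Lemma \ref{neutral} and Rouch\'e's theorem, $\int q_1\Phi_1$ vanishes at some $c_{(1)}=c(m)+O(\kappa)$. We now choose $m$ close to $m_0$, with $\alpha\in\sqrt\nu\,\mathbb Z$, such that
$$
\delta:=m\operatorname{Im}c_{(1)}\sim\kappa^{40\vartheta_0} .
$$
This defines $\eps$. We set $c=\operatorname{Re}c_{(1)}$ and $c_{(n)}=c$ for $n\ge2$. From now on $q_n$, $\Phi_n$ and $\LL_n$ are taken at $c_{(n)}$. Stream functions will lie in
$$
E_n=\{\mathsf d(\tau)\Phi_n+\psi^0\ :\ \mathsf d\in\tilde S^0,\ \psi^0\in S^0\}.
$$
If $\psi\in E_n$, then
\begin{equation}\label{En}
\psi\in\tilde S^1,\qquad\Delta_n\psi\in S^{-1},\qquad\Delta_n\psi-R_c\psi\in S^{-2},\qquad\LL_n\psi\in S^{-1} .
\end{equation}

\subsection{Inverse of the Orr Sommerfeld operator}

\begin{lemma}\label{inverse}
(i) Let $n\ge2$ and $f\in S^{-1}$. There is $\psi\in E_n$, linear in $f$, with $\psi(0)=\psi'(0)=0$ and $\LL_n\psi-f\in\kappa S^{-1}$.

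(ii) There is $\psi_*\in-\Phi_1+S^0$, independent of time, with $\psi_*(0)=\psi_*'(0)=0$ and $\LL_1\psi_*\in\kappa S^{-1}$. The sum $\psi_*+\Phi_1$ is negligible for $y$ bounded away from $0$.

(iii) For $n=1$, (i) holds with $f$ replaced by $f-\mathsf b(f)\Delta_1\psi_*$, where $\mathsf b$ is a linear form with $\mathsf b(f)=O(1)$.

(iv) Let $n\ge1$ and $f\in S^1$. There is $\phi\in S^0$, linear in $f$, with $\phi(0)=0$ and $inm(\UU-c)\phi-\Delta_n\phi-f\in\kappa S^1$.
\end{lemma}

\begin{proof}
Let $f\in S^j$. We extend $f$ to $Y<0$ with compact support, and take the tempered solution on $\mathbb R$ of $inm(Y-c_{(n)})\tilde q-\tilde q''=f$. It belongs to $S^{j-1}$: for large $Y$ one divides repeatedly by $Y-c_{(n)}$, and the remainder is inverted by Airy's Green function. We set
$$
\mathcal A_nf=\Bigl[\chi_0+(1-\chi_0)\frac{Y-c_{(n)}}{\UU-c_{(n)}}\Bigr]\tilde q .
$$
The bracket lies in $1+\kappa\tilde S^1$. Thus $q=\mathcal A_nf\in S^{j-1}$ solves
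\begin{equation}\label{airy}
inm(\UU-c_{(n)})q-q''=f
\end{equation}
up to $\kappa S^j$, and this remains true if we add a multiple of $q_n$. As $q_n(0)\neq0$, this proves (iv), the change from $c_{(1)}$ to $c$ in the formulas being immaterial.

Now let $q\in S^{-2}$ satisfy $\int_0^\infty q\Phi_n=0$. Let $\psi$ solve
$$
\Delta_n\psi-R_{c_{(n)}}\psi=q,\qquad\psi(0)=\psi'(0)=0 .
$$
Then $\Phi_n\psi'-\Phi_n'\psi=-\int_Y^\infty q\Phi_n$. Dividing by $\Phi_n^2$ for large $Y$ and integrating shows that $\psi\in E_n$. Moreover $\LL_n\psi$ differs from the left side of \eqref{airy} by
$$
-inm\chi_0\,\UU''\psi-(R_{c_{(n)}}\psi)''+\alpha_n^2\Delta_n\psi\in\kappa S^{-1}.
$$

For $n\ge2$ we have $\int q_n\Phi_n\to D_n(m_0,c_0)\ne0$. We add to $\mathcal A_nf$ the multiple of $q_n$ which makes $\int q\Phi_n$ vanish. This gives (i).

For $n=1$ we may take $q=q_1$. We obtain a function $\psi$ which equals $\mathsf d\,\Phi_1$ for large $Y$, up to a superexponentially small term. Here $\mathsf d=\int q_1+o(1)$ stays away from $0$. We set $\psi_*=-\psi/\mathsf d$, which gives (ii).

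For (iii), let $\mathcal I(f)=\int\mathcal A_1f\,\Phi_1$. We take $\mathsf b(f)=\mathcal I(f)/\mathcal I(\Delta_1\psi_*)$, and must check that the denominator stays away from $0$. We have $\Delta_1\psi=q_1+R_{c_{(1)}}\psi$. Up to a multiple of $q_1$ and to $O(\kappa)$, $im\mathcal A_1q_1$ equals $\partial_cq_1$. By \eqref{Gn}, the second term contributes
$$
im\,\mathcal I(R_{c_{(1)}}\psi)=\mathsf d\int_0^\infty\UU''\,dY+o(1)=-\int_0^\infty q_1+o(1).
$$
The sum is $im\,\mathcal I(\Delta_1\psi)=\partial_cD_1(m_0,c_0)+o(1)$, which is not zero.
\end{proof}

We also need the mean mode.

\begin{lemma}\label{heat}
Let $j\in\{-1,0\}$ and $f\in\am S^j$. The problem $(\partial_\tau-\partial_Y^2)u=f$, with $u=0$ at $Y=0$ and at $\tau=0$, has an approximate solution $u\in\delta^{-1-j/2}\am S^0$, linear in $f$.
\end{lemma}

\begin{proof}
We cut $f$ off smoothly for $\delta\tau\le1$, where it is negligible, and use Duhamel's formula. Let $f\in S^j$ and $Y\ge1$. We put the derivatives on $f$ near $Y$ when $\sqrt\tau\le Y$, and on the Dirichlet heat kernel otherwise. Up to logarithms,
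$$
|\partial_Y^le^{\tau\partial_Y^2}f|\lesssim(Y+\sqrt\tau)^{j-l}e^{-\eta y}\le Y^{-l}\tau^{j/2}e^{-\eta y}.
$$
Now $\int_0^\infty e^{-\delta\tau}\tau^{j/2}d\tau\lesssim\delta^{-1-j/2}$. The same argument bounds $u$ for $Y\le1$, and applies to time derivatives. The equation then bounds the $Y$ derivatives for $Y\le1$.
\end{proof}

\section{The slow instability}\label{sec3}

In this section the flow depends only on $(\tau,\theta,Y)$. We write
$$
u_\parallel=U_*+\kappa\psi_Y,\qquad v=-\kappa^3m\psi_\theta,\qquad u_\perp=-\mu U_*+\kappa\phi,\qquad\omega=\Delta\psi,
$$
where $\Delta=\partial_Y^2+\kappa^4m^2\partial_\theta^2$. The drift of the layer is
$$
b=\kappa^{-1}\bigl(U_*(\kappa^4t,y)-U_*(0,y)\bigr)\in\kappa\delta^{-1}S^0 .
$$
With an auxiliary force $F$, the equations read, for $n\ge1$,
\begin{align}
\partial_\tau\omega_n+\LL_{n,c}\psi_n&=m\bigl[\psi_\theta(\omega+b_Y)_Y-(\psi_Y+b)\omega_\theta\bigr]_n+F_n,\label{T1}\\
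(\partial_\tau-\partial_Y^2)\partial_Y\psi_0&=m\la\psi_\theta\,\omega\ra+F_0,\label{T2}\\
\partial_\tau\phi+m(\UU-c)\phi_\theta-\Delta\phi&=m\psi_\theta(\phi_Y-\mu\partial_yU_*)-m(\psi_Y+b)\phi_\theta+F^\perp .\label{T3}
\end{align}
Let $\mathcal F$ be the class of forces with $F_n\in S^{-1}$ and $F^\perp_n\in S^1$ for $n\ge1$, and $F_0,F_0^\perp\in S^0$.

\begin{proposition}\label{wave}
For $F\in\kappa^{1/2}\am\mathcal F$, the system \eqref{T1}--\eqref{T3} has an approximate solution, satisfying the no-slip condition exactly, with
$$
\psi_1\in\am(\psi_*+\eps^5E_1),\quad\psi_n\in\eps^5\am E_n\ (n\ge2),\quad\partial_Y\psi_0\in\eps^5\am S^0,\quad\phi\in\delta^{-1/2}\am S^0 .
$$
The means $\partial_Y\psi_0$ and $\phi_0$ vanish at $\tau=0$. The solution is Lipschitz in $F$, with a constant $\eps^{-C_0}$.
\end{proposition}

\begin{proof}
The unknowns of the iteration are sources, in the class
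$$
f_1\in\delta\,\am S^{-1},\qquad f_n\in\delta^{3/4}\am S^{-1}\quad(n=0\hbox{ or }n\ge2).
$$
For $n\ge2$, Lemma \ref{inverse} gives $\psi_n\in\delta^{3/4}\am E_n$. Lemma \ref{heat}, applied to $f_0$ and to $F_0$, gives $\partial_Y\psi_0\in\delta^{1/4}\am S^0$.

For $n=1$ we have $\LL_{1,c}=\LL_1-\delta\Delta_1$. We set $\psi_1=A\psi_*+\tilde\psi$, where $\tilde\psi\in\delta\am E_1$ is given by Lemma \ref{inverse}(iii), and where
$$
A'=\delta A+\mathsf b(f_1),\qquad A(T_*)=a_* .
$$
Since $\delta T_*$ is logarithmic, $A=O(\am)$.

The new sources are the right sides of \eqref{T1} and \eqref{T2}, without $F_0$, minus the linear terms which have not been inverted. We bound them in turn.

\begin{itemize}
\item The terms $\partial_\tau\omega_n$ for $n\ge2$, and $(\partial_\tau-\delta)\Delta_1\tilde\psi$, gain a factor $a_*$.
\item The errors of Lemma \ref{inverse}, the terms containing $b$, and $F_n$, are $O(\kappa^{1/2}\am)$ in $S^{-1}$.
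\item By \eqref{En}, the quadratic terms of \eqref{T1} lie in $S^{-1}$. So does $\la\psi_\theta\omega\ra$. Indeed $R_c$ is real, so $\la\psi_\theta R_c\psi\ra=0$, and the oscillating part of $\omega-R_c\psi$ lies in $S^{-2}$.
\item A product contributes to $n=1$ only if one of its factors is a harmonic other than $\pm1$. It is then $O(a_*\delta^{1/4}\am)=O(\delta^{9/8}\am)$. All other products are $O(a_*\am)=O(\delta^{7/8}\am)$.
\end{itemize}

The map therefore has gain $\delta^{1/8}=\eps^5$. This gives $\psi$, with $A=\am(1+O(\eps^5))$.

Equation \eqref{T3} is linear in $\phi$. We use Lemma \ref{inverse}(iv) and Lemma \ref{heat} with $j=0$, with the weights $\am$ for $\phi_n$, $n\ne0$, and $\delta^{-1/2}\am$ for $\phi_0$. The source of $\phi_0$ is $O(a_*\am)$, and its response is $O(\delta^{-1/8}\am)$. The action of $\phi_0$ on the other harmonics is $O(a_*\delta^{-1/2}\am)$. The linear iteration thus gains $\delta^{3/8}$ at each step.
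\end{proof}

Let us record what the wave looks like at a fixed height $y_->0$, below which $F$ is negligible. We set
$$
d=\kappa a_*,\qquad\sigma=\alpha d,\qquad s=\sigma t .
$$
Thus $d$ is the vertical displacement due to the wave, and $\partial_s$ is comparable to $a_*^{-1}\partial_\tau$. We define $H(s,\theta)$ and $p^b(s,\theta)$, of zero mean, by
\begin{equation}\label{data}
v/\la u_\parallel\ra=m\kappa d\,H_\theta,\qquad p-\la p\ra=\sigma p^b\qquad\hbox{at }y=y_- .
\end{equation}
The parallel momentum equation gives
$$
\kappa^{-2}p_n=-(\UU-c)^2\partial_Y\bigl(\psi_n/(\UU-c)\bigr)+O(\eps^5\am).
$$
Hence $H$ and $p^b$ are $O(1)$.

The variable $s$ ranges over an interval of length $O(\eps^{-5})$. We call \emph{window} a final part of it of length $O(\eps^{-2})$. There $\am=a_*(1+O(\eps^3))$, and \eqref{Gn} gives
\begin{equation}\label{window}
H=2\cos\theta+O(\eps^3),\qquad p^b=-2U_+^2\cos\beta\,\cos\theta+O(\eps^3).
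\end{equation}

\section{The fast instability}\label{sec4}

We fix $0<y_-<\min I$ and $y_+>\max I$, and work in the strip $y_-\le y\le y_+$. We are given $H,p^b=O(1)$, satisfying \eqref{window} in the window.

Let $\ell\sim|\log\kappa|^{-4}$ and $L=\ell^{-2/3}$. The window is made of $n_*=[\eps^{-2}]$ consecutive \emph{slots} of length $2L$ in $s$. Each slot will contain one pulse.

\subsection{Rewriting Navier Stokes equations}

In each slot we introduce a second phase,
$$
\Theta=k\bigl(z+\sigma\ell x+\zeta(s,y)+d\,\zeta^1(s,y,\theta)\bigr),\qquad\kappa^4k^2=\sigma\gamma .
$$
The constant $\gamma>0$ is chosen below. Note that $k^{-1}=O(\kappa^{1-})$. We adjust $\gamma$ and $\ell$ by factors $1+o(1)$, so that $k$ and $k\sigma\ell$ lie in $\sqrt\nu\,\mathbb Z$. A bar denotes the mean in $\Theta$. We look for
$$
u=U+d\,u^1,\qquad(v,w)=\sigma(\mathbf V+\mathbf v^1),
$$
$$
p=\sigma p^b+\alpha\sigma p^1+\sigma^2P+k^{-1}\partial_\Theta^{-1}(\alpha\sigma\Pi^1+\sigma^2\Pi),
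$$
where $\mathbf V=(V,W)$ and $\mathbf v^1=(v^1,w^1)$. The functions $U,\mathbf V,P,\Pi$ do not depend on $\theta$, and those with a superscript $1$ have zero mean in $\theta$. The pressures $P,p^1$ do not depend on $\Theta$, while $\bar\Pi=\bar\Pi^1=0$. We take $\bar V=0$ and write $a=U-\bar U$ for the streak.

The parts of the unknowns which have zero mean in $\Theta$ are called \emph{fluctuations}. They will be supported in $\operatorname{supp}\chi$ and inside the slots, so $\zeta$ and $\zeta^1$ are only needed there.

Let $\sigma(\Omega+\Omega^1)$ be the material derivative of $\Theta$, split in the same way. We fix the phase by requiring $\bar\Omega=\bar\Omega^1=0$. The material derivative is then
$$
\alpha\Bigl(u+\mu w-\frac{\kappa c}{\cos\beta}\Bigr)\partial_\theta+\sigma\bigl(\partial_s+(V+v^1)\partial_y+(\Omega+\Omega^1)\partial_\Theta\bigr).
$$
We set
$$
\xi=\zeta_y,\qquad J=1+\xi^2,\qquad\mathbf N=(\xi,1),\qquad\mathbf E=(1,-\xi).
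$$

We insert this form in the momentum equations, in the divergence, and in the definition of $\Omega+\Omega^1$. The letter $\RR$ denotes any polynomial expression in the unknowns, their derivatives, and their means or primitives in the phases, whose coefficients are $O(\kappa^{1-})$. It collects the terms which carry a factor $d$, $\alpha$, $\kappa c$ or $k^{-1}$. The parts with zero mean in $\theta$ give
\begin{equation}\label{fast}
\begin{aligned}
Uu^1_\theta+v^1U_y+\Omega^1U_\Theta&=\RR,&\qquad u^1_\theta+v^1_y+\Omega^1_\Theta&=\RR,\\
U\mathbf v^1_\theta+(p^1_y,\mu p^b_\theta)+\Pi^1\mathbf N&=\RR,&\qquad\mathbf v^1\cdot\mathbf N+U\zeta^1_\theta&=\RR .
\end{aligned}
\end{equation}
With $\mathcal D=\partial_s+V\partial_y+\Omega\partial_\Theta-\gamma J\partial_\Theta^2$, the means in $\theta$ give
\begin{equation}\label{slow}
\begin{aligned}
\mathcal DU&=\RR,&\qquad V_y+\Omega_\Theta&=0,\\
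\mathcal D\mathbf V+(P_y,0)+\Pi\mathbf N+\mathbf G&=\RR,&\qquad\mathbf V\cdot\mathbf N+\ell U+\zeta_s&=\RR .
\end{aligned}
\end{equation}
The force exerted by the wave is
$$
\mathbf G=\la u^1\mathbf v^1_\theta+v^1\mathbf v^1_y+\Omega^1\mathbf v^1_\Theta\ra+\bigl(\la\zeta^1_y\Pi^1\ra,0\bigr).
$$
We impose \eqref{data}, which reads $v^1/\bar U=H_\theta+\RR$ and $p^1=0$ at $y=y_-$. We also impose $\bar U=U_0$ and $\bar W=0$ at $s=0$.

\begin{proposition}\label{pulses}
This problem has an approximate solution in which all the unknowns are $O(1)$, and which has the following properties.

(i) At the final time the fluctuations vanish and $\bar U=U_1+O(\eps^{1/2})$.

(ii) Outside $I$, $\bar U=U_0+O(\kappa^{1-})$ and $\bar W=O(\kappa^{1-})$.

(iii) It is Lipschitz in $(H,p^b)$, with a constant $\eps^{-C_0}$.

(iv) Before the window, and for $y\le\min I$, it coincides with the solution obtained for $\chi=0$. The latter has no fluctuations.
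\end{proposition}

The rest of the section is the proof.

\subsection{Response to the wave}

Given $U>0$ and $\xi$, the system \eqref{fast} is linear and can be solved explicitly. We give the formulas when its right sides vanish. Given right sides only add known terms to each of them.

We write $\mathbf v^1=U\mathbf X_\theta$, with $\mathbf X=(X_2,X_3)$. The first line of \eqref{fast} gives $\partial_y\partial_\theta X_2+\partial_\Theta(\Omega^1/U)=0$. The second component of the third equation gives the mean of $U^2X_3$. Thus
\begin{equation}\label{means}
\overline{X_2}=H,\qquad\overline{U^2X_3}=K,\qquad\hbox{where }K_\theta=-\mu p^b,\ \la K\ra=0 .
\end{equation}
The first identity is important: \emph{the mean displacement crosses the strip unchanged, whatever $U$ is}.

By the second line of \eqref{fast}, the quantities $Q=U^2\mathbf X\cdot\mathbf E$ and $X_N=\mathbf X\cdot\mathbf N=-\zeta^1$ do not depend on $\Theta$. Let $m_\pm=\overline{U^{\pm2}}$. Then \eqref{means} yields
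\begin{equation}\label{QX}
Q=J\,\frac{m_+H-\xi K}{m_+m_-+\xi^2},\qquad X_N=J\,\frac{m_-K+\xi H}{m_+m_-+\xi^2}.
\end{equation}
The equations now give $\Pi^1$, $p^1$, $\Omega^1$ and $u^1$. The solution is smooth in $(U,\xi)$, and involves only integrations in $y$ from $y_-$.

When $a=0$ we get
\begin{equation}\label{nostreak}
\mathbf X=(H,Z),\quad Z=K/\bar U^2,\qquad u^1=-H\bar U_y,\qquad\la v^1w^1\ra=\la H_\theta K_\theta\ra .
\end{equation}
These do not involve $\xi$, and the last quantity does not depend on $y$.

For the leading terms of \eqref{window} we have $\la H_\theta K_\theta\ra=0$: the two components of the displacement are in quadrature. We set
$$
\mathsf h=\la H_\theta^2\ra=2,\qquad\mathsf z=\la Z_\theta^2\ra=2U_+^4\sin^2\beta/\bar U^4,\qquad\BB=4\bar U_y(\mathsf z-\mathsf h).
$$

\begin{lemma}\label{response}
For these data, and with zero right sides in \eqref{fast},
\begin{align}
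\mathbf E\cdot(\mathbf G-\bar{\mathbf G})&=\BB a/J+\hbox{terms at least quadratic in }a,\label{force}\\
\overline{\la v^1w^1\ra}&=\frac{\xi\BB\,\overline{a^2}}{\bar U_yJ^2}+\hbox{terms at least cubic in }a.\label{stress}
\end{align}
\end{lemma}

\begin{proof}
Let $X_E=H-\xi Z$ and $X_N=Z+\xi H$. At first order in $a$, the fluctuations of $\mathbf v^1$ and $u^1$, and $\Pi^1$, are
$$
\mathbf v'=a\,\partial_\theta\Bigl((H,Z)-\frac{2X_E}J\mathbf E\Bigr),\qquad
u'=\frac{2a\bar U_yX_E}{J\bar U}-Ha_y,\qquad
\Pi^1=-\frac{2a\bar U}J\partial_\theta^2X_N .
$$
Both $\Omega^1$ and $\mathbf v^1_\Theta$ are of first order, so their product does not contribute. After an integration by parts in $\theta$, the linear part of $\mathbf G$ is
$$
\la H_\theta(\bar U\mathbf v')_y\ra+\la u'\bar U(H,Z)_{\theta\theta}\ra+\la v'(\bar U(H,Z)_\theta)_y\ra+\bigl(\la\zeta^1_y\Pi^1\ra,0\bigr).
$$
We use the quadrature of $H$ and $Z$, and $Z_y=-2\bar U_yZ/\bar U$. The scalar products of these four terms with $\mathbf E$ are
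\begin{gather*}
-\mathsf h(\bar Ua)_y+2\mathsf h\bar Ua\,\xi\xi_y/J,\qquad
\mathsf h\bar Ua_y-2a\bar U_y(\mathsf h+\xi^2\mathsf z)/J,\\
a\bar U_y\bigl(\mathsf h-2(\mathsf h-\xi^2\mathsf z)/J\bigr),\qquad
\bigl(4a\bar U_y\mathsf z-2\mathsf h\bar Ua\,\xi\xi_y\bigr)/J .
\end{gather*}
Their sum is $\BB a/J$.

Next, \eqref{QX} gives the exact formula
$$
\overline{\la v^1w^1\ra}=\xi\,\frac{(m_+m_--1)\bigl(m_-\la K_\theta^2\ra-m_+\mathsf h\bigr)}{(m_+m_-+\xi^2)^2}.
$$
Since $m_+m_--1=4\overline{a^2}/\bar U^2$ at second order, \eqref{stress} follows.
\end{proof}

We can now reduce \eqref{slow}. Its means in $\Theta$ are
\begin{equation}\label{mean}
\bar U_s+\partial_y\overline{aV}=\RR,\qquad
\bar W_s+\partial_y\bigl(\overline{VW}+\overline{\la v^1w^1\ra}\bigr)=\RR,\qquad
\zeta_s=-\ell\bar U-\bar W+\RR,
\end{equation}
together with an equation which gives $P$. Its fluctuating part gives $\Omega$, $\Pi$, and
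$$
W-\bar W=-\xi V-\ell a+\RR .
$$
Two equations remain: the one for $a$, and the scalar product of the momentum equation with $\mathbf E$. We simplify the second with the help of the first and of $\xi_s=-\ell\bar U_y-\bar W_y+\RR$. By \eqref{force}, we obtain
\begin{equation}\label{streak}
(\partial_s-\gamma J\partial_\Theta^2)\begin{pmatrix}a\\JV\end{pmatrix}
+\frac1J\begin{pmatrix}0&\bar U_y\\\BB&0\end{pmatrix}\begin{pmatrix}a\\JV\end{pmatrix}=\mathcal Q .
\end{equation}
Here $\mathcal Q$ consists of terms at least quadratic in the fluctuations, and of fluctuations multiplied by $O(\eps^3)$, the error in \eqref{window}, or by $O(\kappa^{1-})$.

By \eqref{beta}, $\BB\bar U_y>0$ on $I$ for all the profiles between $U_0$ and $U_1$. This is the instability.

\subsection{One pulse}

Consider the slot number $j$, $0\le j<n_*$, with the origin of $s$ at its center. Let $U_j(y)$ and $W_j(y)$ be the mean profiles at its beginning. We assume that
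\begin{equation}\label{profiles}
U_j=U_0+\frac j{n_*}(\chi^2)'+O(\eps^{1/4}),\qquad W_j=-\ell\,\frac j{n_*}(\chi^2)'+O(\eps^{1/4}).
\end{equation}
Let $\BB_j$ be the corresponding value of $\BB$, and let $\lambda_j=(\BB_jU_j')^{1/2}$. We fix $\gamma$, once and for all, such that $\lambda_j\ge2\gamma$ on $I$. We define $\xi_j<0$ on $I$, and the leading order tilt $\xi^0$, by
$$
(1+\xi_j^2)^2=\lambda_j/\gamma,\qquad\xi^0=\xi_j-s\,(\ell U_j'+W_j'),\qquad J^0=1+(\xi^0)^2 .
$$
By \eqref{profiles}, $\ell U_j'+W_j'=\ell U_0'+O(\eps^{1/4})$, which is positive and of order $\ell$.

We freeze the left side of \eqref{streak}, replacing $\bar U,\BB,J$ by $U_j,\BB_j,J^0$. Its matrix has eigenvectors which do not depend on $s$. On the harmonic $e^{il\Theta}$ the growth rates are
$$
\Lambda_{l,\pm}=\pm\lambda_j/J^0-l^2\gamma J^0 .
$$
On the slot, $\Lambda_{\pm1,+}$ vanishes at $s=0$ and has a negative derivative of order $\ell$. All the other rates are below $-c_2l^2$, for some $c_2>0$.

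The \emph{principal pulse} is the solution
$$
a^0=\mathsf c_j(y)\chi(y)\exp\Bigl(\int_0^s\Lambda_{1,+}\Bigr)\cos\Theta,\qquad V^0=-\frac{\lambda_j}{J^0U_j'}\,a^0 .
$$
It is bounded by $\Gamma(s)=e^{-c_3\ell s^2}$, for some small $c_3>0$. Since $\ell L^2\sim|\log\kappa|^{4/3}$, this weight is $O(\kappa^\infty)$ for $|s|\ge L/2$. We therefore multiply all fluctuations, and their sources, by a cut-off in $s/L$. The errors so created are negligible.

We choose the smooth function $\mathsf c_j>0$ such that
\begin{equation}\label{impulse}
-\int_{-L}^L\overline{a^0V^0}\,ds=\frac{\chi^2}{n_*}.
\end{equation}
Then $a^0$ and $V^0$ are $O(\eps\Gamma)$.

Let $W^0=-\xi^0V^0-\ell a^0$. Since $(V^0)^2=\BB_j(a^0)^2/(U_j'(J^0)^2)$, the stress \eqref{stress} cancels a part of $\overline{V^0W^0}$:
\begin{equation}\label{cancel}
\overline{V^0W^0}+\frac{\xi^0\BB_j\overline{(a^0)^2}}{U_j'(J^0)^2}=-\ell\,\overline{a^0V^0}.
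\end{equation}
By \eqref{impulse} and \eqref{cancel}, the effect of a principal pulse on $(\bar U,\bar W)$ does not depend on $(U_j,W_j)$. This is what allows us to use $n_*$ pulses without any loss.

Finally, the frozen system with a source which is $O(\Gamma)$ has a solution which is $O(\Gamma)$. We integrate the modes $(\pm1,+)$ from $s=0$. For $c_3$ small their propagator from $s'$ to $s$, with $s'$ between $0$ and $s$, is bounded by $\Gamma(s)/\Gamma(s')$. We integrate the other modes from $s=-L$, using $|\Gamma'/\Gamma|=o(1)$. Derivatives in $y$ only produce powers of $s$, which are logarithmic.

\subsection{Construction of the train of pulses}

We iterate on sources $\ff=(\ff_U,\ff_W,\ff_\zeta,\ff_a,\ff_*)$. The last one stands for all the terms $\RR$ in \eqref{fast}, in the condition at $y_-$, and in the formulas for $W-\bar W$, $\Pi$ and $P$. The class $\mathcal X$ is defined by the weights
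$$
\begin{array}{c|c|c|c}
\ff_U,\ \ff_W&\ff_\zeta&\ff_a&\ff_*\\\hline
\eps^2\hbox{ in the window, }\eps^{10}\hbox{ before}&\eps&\eps^{3/2}\Gamma&\kappa^{1/4}
\end{array}
$$
The fluctuating part of $\ff_*$ carries an extra factor $\Gamma$. It is supported in $\operatorname{supp}\chi$, as is $\ff_a$.

Given $\ff\in\eps^{1/4}\mathcal X$, we build a flow as follows.

\begin{enumerate}
\item We solve
$$
\bar U_s=-\partial_y\overline{a^0V^0}+\ff_U,\qquad\bar W_s=\ell\,\partial_y\overline{a^0V^0}+\ff_W,
$$
where in each slot the principal pulse is built on the current $(U_j,W_j)$. By \eqref{impulse},
\begin{equation}\label{Uj}
U_j=U_0+\frac j{n_*}(\chi^2)'+\int\ff_U\,ds,\qquad W_j=-\ell\,\frac j{n_*}(\chi^2)'+\int\ff_W\,ds .
\end{equation}
Hence \eqref{profiles} holds. Inside a slot, $\bar U-U_j$ and $\bar W-W_j$ are $O(\eps^2)$.

\item We solve $\zeta_s=-\ell U_j-W_j+\ff_\zeta$, with $\zeta_y=\xi_j$ at the center of the slot. Then $\xi-\xi^0=O(\eps)$.

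\item We let $(a,J^0V)$ be the principal pulse plus the solution of the frozen system with source $\ff_a$. This correction is $O(\eps^{3/2}\Gamma)$.

\item We compute the remaining unknowns, solving \eqref{fast} with right side $\ff_*$.
\end{enumerate}

The new sources $\Psi(\ff)$ are the values which \eqref{fast}, \eqref{mean} and \eqref{streak} require. They satisfy the following bounds.

\begin{itemize}
\item The new $\ff_a$ is $\mathcal Q$ plus the error made in freezing \eqref{streak}. It is $O(\eps^2\Gamma)$.
\item In the window, the new $\ff_U$ is $-\partial_y(\overline{aV}-\overline{a^0V^0})+\RR=O(\eps^{5/2})$.
\item In the window, the new $\ff_W$ is
$$
-\partial_y\bigl(\overline{VW}+\overline{\la v^1w^1\ra}+\ell\,\overline{a^0V^0}\bigr)+\RR .
$$
By \eqref{stress}, \eqref{cancel} and \eqref{window}, it is $O(\eps^{5/2})$.
\item Before the window, both are $O(\kappa^{1/4})$, by \eqref{nostreak}.
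\item The new $\ff_\zeta$ is $O(\eps^2)$, and the new $\ff_*$ is $O(\kappa^{1-})$.
\end{itemize}

Thus $\Psi(\ff)\in\eps^{1/2}\mathcal X$. Suppose that $\ff$ changes by an element of $\rho\mathcal X$. By \eqref{Uj}, $U_j$ and $W_j$ change by $O(\rho)$, uniformly in $j$. Identity \eqref{cancel} holds for all $(U_j,W_j)$, so each new source changes by $\rho$ times the bound above. Hence $\Psi$ has gain $\eps^{1/2}$, and Section \ref{secfix} provides an approximate solution. It is smooth across the ends of the slots, since the flow does not involve $\zeta$ where the fluctuations vanish.

Point (i) follows from \eqref{Uj}. Outside $I$ there are no fluctuations. By \eqref{nostreak}, the equations \eqref{mean} then reduce to $\bar U_s=\RR$ and $\bar W_s=\RR$, which gives (ii). Point (iii) follows from Section \ref{secfix}. Point (iv) holds for each iterate, because the construction proceeds forward from one slot to the next and upward from $y_-$. This proves Proposition \ref{pulses}. \qed

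\section{Proof of the Theorems}\label{sec5}

\subsection{Proof of Theorem \ref{th2}}

The pulses modify the wave above $I$. We show that this modification is small, and we absorb it through the auxiliary force $F$.

We fix $y_1\in(\max I,y_+)$. Let $F\in\kappa^{1/2}\am\mathcal F$ be negligible for $y\le y_1$. Let $\mathbf u^F$ be the flow of Proposition \ref{wave}, and define $(H,p^b)$ by \eqref{data}. Let $\mathbf u^\chi$ and $\mathbf u^0$ be the flows of Proposition \ref{pulses} for these data, with and without pulses.

\subsubsection*{Identification below $y_1$}

The difference $\mathbf u^0-\mathbf u^F$ is negligible for $y_-\le y\le y_1$.

Indeed, both flows are independent of $\Theta$. They are approximate solutions there, with the same data at $y_-$ and at $t=0$. Their components $(u_\parallel,v,p)$ obey closed equations, of the form \eqref{fast}--\eqref{slow} with $\mu=0$:
$$
\partial_s\la u_\parallel\ra=\RR,\qquad\partial_y\bigl(v^1/\la u_\parallel\ra\bigr)=\RR,\qquad\partial_y(p/\sigma)=\RR .
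$$
The oscillating part of $u_\parallel$ is given by the divergence condition. If the differences of these unknowns are $O(\rho)$, then integrating in $s$ and in $y$ shows that they are $O(\kappa^{1-}\rho)$, up to negligible terms. We repeat this argument as many times as needed.

The same applies to $u_\perp$. Its oscillating part is obtained by inverting $\la u_\parallel\ra\partial_\theta$, and its mean by integrating in $s$.

\subsubsection*{The trace of the pulses above $I$}

Let $\mathbf r=\overline{\mathbf u^\chi}-\mathbf u^0$. It vanishes before the window and for $y\le\min I$. Up to a negligible change, its components $(r_\parallel,r_2)$ derive from a stream function, whose harmonics we denote by $\varrho_n$.

We estimate $\mathbf r$ for $\max I\le y\le y_+$. By \eqref{means}, \eqref{nostreak} and Proposition \ref{pulses}(ii), both flows satisfy there
$$
v^1=U_0H_\theta+O(\kappa^{1-}),\qquad u^1=-HU_0'+O(\kappa^{1-}),\qquad p=\sigma p^b+O(\kappa^3).
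$$
Hence $r_2$ and the difference of the pressures are $O(\kappa^{3-})$. The oscillating horizontal part of $\mathbf r$ is $O(\kappa^{2-})$, and its mean is $O(\kappa^{1-})$.

The equation for this mean improves the last bound. The Reynolds stresses of the two flows differ by $O(\kappa^{4-})$, and they act during a time $t=O(\kappa^{-2-})$. So $\la\mathbf r\ra=O(\kappa^{2-})$.

In particular $\varrho_n=O(\kappa^{2-})$. Subtracting the parallel momentum equations of the two flows, we get
$$
U_*\partial_y\varrho_n-\varrho_n\partial_yU_*=O(\kappa^{3-}).
$$
By \eqref{Gn}, $\kappa\Phi_n=U_*+O(\kappa)$ in this region. Therefore
\begin{equation}\label{trace}
\varrho_n=\mathsf d_n(s)\,\kappa\Phi_n+O(\kappa^{3-}),\qquad\mathsf d_n=O(\kappa^{2-}).
\end{equation}

We extend $\mathbf r$ to a divergence free field $\tilde{\mathbf r}$ on the half space, without changing it for $y\le y_1$. We keep the first term of \eqref{trace} for all larger $y$. We cut off its second term, the mean of $r_\parallel$, and $r_\perp$, between $y_1$ and $y_+$.

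In the units of Section \ref{sec3}, and for $y\ge\max I$, the field $\tilde{\mathbf r}$ then has
\begin{equation}\label{rclass}
\psi_n\in\kappa^{1-}\am E_n,\qquad\partial_Y\psi_0\in\kappa^{1-}\am S^0,\qquad\phi\in\kappa^{1-}\am S^0 .
\end{equation}

\subsubsection*{Choice of the auxiliary force}

For $y\ge\max I$, let $B(F)$ be the change in the error of the unforced system \eqref{T1}--\eqref{T3} when $\tilde{\mathbf r}$ is added to $\mathbf u^F$. By \eqref{rclass} and \eqref{En},
$$
B(F)\in\kappa^{1-}\am\mathcal F .
$$
It is negligible for $y\le y_1$, because there $\mathbf u^F$ and $\mathbf u^F+\tilde{\mathbf r}$ coincide, up to negligible terms, with the approximate solutions $\mathbf u^0$ and $\overline{\mathbf u^\chi}$. We cut it off between $\max I$ and $y_1$.

The estimates of $\mathbf r$ come from explicit small factors in the equations. They thus hold for differences, and Propositions \ref{wave} and \ref{pulses} are Lipschitz with constants $\eps^{-C_0}$. So $F\mapsto-B(F)$ has Lipschitz constant $\kappa^{1-}$, up to negligible terms.

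A finite number of iterations gives $F\in\kappa^{1/2}\am\mathcal F$ such that $F+B(F)$ is negligible. We choose the number of these iterations first, and then $M$ and the lengths of the iterations of Sections \ref{sec3} and \ref{sec4}.

\subsubsection*{Conclusion}

We set
$$
\mathbf u=\mathbf u^F+\tilde{\mathbf r}+(\mathbf u^\chi-\overline{\mathbf u^\chi}).
$$
This field vanishes at the wall. It equals $\mathbf u^F$ for $y\le\min I$, and it equals $\mathbf u^\chi$ on $[y_-,y_1]$ up to a negligible term. Above $I$ its error is $F+B(F)$, up to a negligible term.

The divergence of $\mathbf u$ is negligible, is supported in $I$, and has zero integral. We remove it by a negligible correction supported in $I$.

Let us check that the remaining error in the momentum equation is a negligible force. Its fluctuating part is negligible, with a pressure supported in $I$. Its other part depends only on $(t,\theta,y)$. The perpendicular component of this part, the mean of its parallel component, and its curl in the plane of the wave are negligible and decay exponentially. It is therefore a gradient plus a negligible and decaying field.

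At $t=0$, the difference between $\mathbf u$ and the layer is bounded by $\am(0)\le\kappa^M$ times fixed powers of $\kappa^{-1}$, and it decays exponentially on the scale $y\sim\kappa^{-1}$. Each derivative in the original variables costs a fixed power of $\nu$. Hence \eqref{small} holds if $M$ and the numbers of iterations are large enough.

In the original variables the final time is
$$
T^\nu=C\sqrt\nu\,\kappa^{-2}T_*\le\nu^{1/4-\vartheta},
$$
provided $\vartheta_0$ is small enough. At that time, $\mathbf u^F$ differs from $(U_0,0,0)$ by $O(\kappa^{1-})$, and $\tilde{\mathbf r}$ is $O(\kappa^{1-})$ outside $I$. On $I$, Proposition \ref{pulses}(i) gives $\mathbf u=(U_1,0,0)+O(\eps^{1/2})$. This proves Theorem \ref{th2}. \qed

\subsection{Proof of Theorem \ref{th1}}

Since $U_0'(0)>0$, there is an interval $I$ close to the wall on which $U_0'>0$ and $0<U_0<U_+$. Any small enough nonzero $\chi$ supported inside $I$ satisfies the assumptions of Theorem \ref{th2}. As $T^\nu\to0$, we may take $\sigma_0=\frac12\|(\chi^2)'\|_{L^\infty}$. \qed

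\subsection{Proof of Theorem \ref{th3}}

Let $\eta_1>0$. Choose a smooth function $\rho$, compactly supported in $(0,\infty)$, with $0\le\rho<1$ and $\int\rho U_0'\ge U_+-\eta_1$.

Let $b_1,b_2\ge0$ be bump functions. The first is supported in $(0,\eta_1)$, to the left of the support of $\rho$, and the second far to its right. We choose their masses, which are then positive, such that
$$
\Sigma''=b_1-\rho U_0'+b_2
$$
has a compactly supported solution $\Sigma$. This function is convex, then concave, then convex, so it is positive inside its support. We take bumps which, at distance $e$ from the two ends of this support, equal multiples of $(\exp(-1/e))''$. Then $\chi=\sqrt\Sigma$ is smooth.

The profile $U_1=U_0+\Sigma'$ is strictly increasing from $0$ to $U_+$, so Theorem \ref{th2} applies. The mass of $b_2$ tends to $0$ as its support moves to infinity. We may thus assume that $\int b_1\ge U_+-2\eta_1$. Then $U_1\ge U_+-2\eta_1$ on $[\eta_1,\infty)$.

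We let $\eta_1\to0$ and $N\to\infty$ slowly as $\nu\to0$. This gives the first claim. For the second, the velocity rises from $0$ to $U_+-o(1)$ over a height $o(\sqrt\nu)$. Hence $\sqrt\nu\,\|\nabla u^\nu(T^\nu)\|_{L^2}^2\to\infty$, while this quantity is bounded for $u^P$. \qed

\end{document}
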